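\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\eps}{\varepsilon}

\title{\textsc{Kazhdan Groups in the Brin--Thompson Group $2V$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hyperbolic subgroups of Brin's group $2V$ through its action on the square of the Cantor set. We show that every torsion-free hyperbolic group of cohomological dimension at most two embeds in $2V$. It follows that $2V$ contains infinite groups with Kazhdan's property (T), so no group $nV$ with $n\geq 2$ has the Haagerup property, although $V=1V$ does. In our embeddings, one open set is moved off itself by every non-trivial element. We also show that no other torsion-free hyperbolic group has an embedding of this kind.
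\end{abstract}

\section{Introduction}

This paper concerns the subgroups of the higher dimensional Thompson groups $nV$ of Brin \cite{Brin}. Farley \cite{Farley} proved that $V=1V$ has the Haagerup property, and so has no infinite subgroup with property (T). As far as we know, both statements were undecided for every $nV$ with $n\geq 2$. We show that both fail, by embedding a large class of hyperbolic groups in $2V$.

Write $\mathcal H$ for the class of groups which
\begin{enumerate}
\item are word hyperbolic,
\item are torsion-free, and
\item have cohomological dimension at most two.
\end{enumerate}
Our two principal results follow.

\begin{theorem}\label{embedding}
Every group in $\mathcal H$ embeds in $2V$.
\end{theorem}

In Gromov's density model, a random group at density $d<1/2$ is infinite and lies in $\mathcal H$ with overwhelming probability \cite[Theorem 11]{Ollivier}. If $d>1/3$ and the relator length is divisible by three, it also has property (T) \cite{Zuk,KK}. Now $2V$ embeds in $nV$ for $n\geq 2$, the Haagerup property passes to subgroups, and a discrete group with both properties is finite. Theorem \ref{embedding} therefore gives the following.

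\begin{theorem}\label{haagerup}
For every $n\geq 2$, the group $nV$ contains an infinite group with property (T). In particular, $nV$ does not have the Haagerup property.
\end{theorem}

We place these results among earlier ones. Bleak and Salazar-D\'iaz \cite{BS} showed that $Z^2*Z$ does not embed in $V$. Further obstructions come from the fact that orbit graphs of finitely generated subgroups of $V$ are quasi-isometric to trees \cite{HSZ,BDPR}. In higher dimensions, Belk, Bleak and Matucci \cite{BBM} embedded every right-angled Artin group in some $nV$, and Salo \cite{Salo} showed that $n=2$ suffices. The hyperbolic groups reached in this way are virtually special, so they have the Haagerup property. Callard and Salo \cite{CS} found a distorted cyclic subgroup of $2V$. This excludes proper actions on CAT(0) cube complexes, but does not decide the Haagerup property.

Our embeddings yield analogues of the \emph{demonstrative} groups which Bleak and Salazar-D\'iaz introduced in \cite{BS} to build free products in $V$. We use the topological form of their definition: a subgroup $G\leq nV$ is demonstrative if there is a non-empty open set $U$ with $Ug\cap U=\emptyset$ for all $g\in G\setminus\{1\}$. Bennett and Bleak \cite{BennettBleak} proved that the finitely generated groups with a demonstrative embedding in $V$ are exactly the virtually free groups. We obtain Theorem \ref{embedding} from an analogue of this for $2V$.

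\begin{theorem}\label{demonstrative}
A torsion-free hyperbolic group is isomorphic to a demonstrative subgroup of $2V$ if and only if it belongs to $\mathcal H$.
\end{theorem}

We construct the orbit of $U$ first, and the action afterwards. To each $g\in G$ we assign a clopen set, by writing a path from $1$ to $g$ into the two coordinates of the Cantor square. These sets are disjoint and their union is dense. We arrange that the set for $g$ is carried to the set for $ga$, with $a$ a generator, by one of finitely many maps. Density then forces these maps to fit together and to satisfy the relations of $G$. The difficulty is that the paths to $g$ and $ga$ may have separated arbitrarily long ago. We handle this by alternating between two ways of writing, so that the place where they separated stays within reach.

Several ingredients have antecedents. Buyalo, Dranishnikov and Schroeder \cite{BDS} embed a hyperbolic group $G$ quasi-isometrically in a product of $\dim\partial G+1$ binary trees. Their embedding comes with no action, but their idea of postponing what is written influenced ours. Covers of $\partial G$ governed by finitely many types appear in work of Coornaert and Papadopoulos \cite{CP} and of Pawlik \cite{Pawlik}, and Lemma \ref{separation} and Proposition \ref{layers} are in that tradition. The use of asymptotic dimension to restrict subgroups of $nV$, which gives the easy direction of Theorem \ref{demonstrative}, is due to Matte Bon \cite{MatteBon}.

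Two questions remain.

\begin{question}
Does every hyperbolic group embed in $nV$ for some $n$?
\end{question}

\begin{question}
Does every hyperbolic group whose boundary has dimension at most one, with or without torsion, have a demonstrative embedding in $2V$?
\end{question}

\section{Basic tools}

Here we fix notation and collect the facts we need about Cantor sets, hyperbolic groups and dimension.

\subsection{The Cantor square and the group $2V$}

Let $\C=\{0,1\}^{\mathbb N}$. For a finite binary word $p$, let $[p]$ be the set of sequences beginning with $p$. A \emph{box} is a set $[p]\times[q]\subset\C^2$, and its \emph{size} is $|p|+|q|$. A \emph{code} is a finite set of words such that every sequence in $\C$ has exactly one prefix in the set. There are codes of every positive cardinality. The \emph{trivial code} consists of the empty word, and no other code contains the empty word.

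A \emph{prefix replacement} is a map $(pX,qY)\mapsto(p'X,q'Y)$ from one box onto another. Call a map between finite disjoint unions of copies of $\C^2$ \emph{tame} if it is defined on a clopen subset and is locally a prefix replacement. Tame maps act on the right, so we compose them from left to right. Compositions of tame maps are tame, and an injective tame map has clopen image and tame inverse.

The group $2V$ is the group of tame bijections of $\C^2$. Using a code with $k$ words in the first coordinate, we may identify $\C^2$ tamely with a disjoint union of $k$ copies of itself. We may therefore realize $2V$ on any such union.

Given a code $P$ and a word $c$, \emph{inserting $c$ after $P$ in the first coordinate} means applying the map
\[
(pX,Y)\longmapsto (pcX,Y)\qquad(p\in P).
\]
Insertion in the second coordinate is defined in the same way.

\begin{lemma}\label{insertion}
Fix a coordinate and codes $P$ and $Q$. For $c\in Q$, let $I_c$ insert $c$ after $P$ in that coordinate.
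\begin{enumerate}
\item The maps $I_c$ are injective and tame, and their images partition $\C^2$.
\item Given a box $B$ and $c_0\in Q$, there are $c\in Q$ and a box $B'$ with $B'I_c\subset B$, such that either $B'$ has smaller size than $B$, or $B'=B$ and $c=c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point holds because $P$ and $Q$ are codes. For the second, we treat the first coordinate and write $B=[u]\times[w]$. If $Q$ is trivial, or if no proper prefix of $u$ lies in $P$, then $BI_{c_0}\subset B$. Otherwise $u=pu'$ with $p\in P$ and $u'$ non-empty, and there is a non-empty $c\in Q$ such that one of $c$ and $u'$ is a prefix of the other. Delete the first $\min(|c|,|u'|)$ letters of $u'$ to obtain $u''$, and take $B'=[pu'']\times[w]$.
\end{proof}

\subsection{Hyperbolic groups}

Let $G$ be an infinite hyperbolic group with a finite symmetric generating set $A$. Let $d$ be the left-invariant word metric, and put $|g|=d(1,g)$ and $\Sigma_h=\{g:|g|=h\}$. The Gromov product
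\[
(x\cdot y)=\tfrac12\bigl(|x|+|y|-d(x,y)\bigr)
\]
is at least $|x|-d(x,y)$ and at most $\min(|x|,|y|)$. An \emph{$h$-ancestor} of $x$ is a point of $\Sigma_h$ on a geodesic from $1$ to $x$. Since triangles are thin, there is an integer $\delta\geq1$ with the following property.
\begin{itemize}
\item[(H)] If $(x\cdot y)\geq h$, then every $h$-ancestor of $x$ is within $\delta$ of every $h$-ancestor of $y$.
\end{itemize}

The group acts by homeomorphisms on the compact metrizable space $\overline G=G\cup\partial G$, in which $G$ is a dense set of isolated points. If $x_n$ converges to a point of $\partial G$, then $y_n$ converges to the same point exactly when $(x_n\cdot y_n)\to\infty$. See \cite[III.H]{BH} for these facts.

The \emph{$N$-profile} of $v\in G$ is the function
\[
t_N(v):u\longmapsto |vu|-|v|\qquad(|u|\leq N).
\]
For each $N$ there are finitely many profiles. The \emph{cone} of $v$ is the set of $x$ with $|x|=|v|+d(v,x)$, and we write $O_v$ for its closure in $\overline G$. Cannon showed that there is $N_0$ such that $v^{-1}O_v$ depends only on $t_{N_0}(v)$; see \cite{Cannon} or the proof of \cite[III.$\Gamma$.2.18]{BH}.

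\begin{lemma}\label{separation}
Suppose $G$ is torsion-free. Let $M$ be the number of elements of length at most $\delta$, and let $N\geq 3M\delta$. If $v,w\in\Sigma_h$ are distinct and $d(v,w)\leq2\delta$, then $t_N(v)\neq t_N(w)$.
\end{lemma}

\begin{proof}
Suppose the profiles agree, and put $u=v^{-1}w$. Then $|vuy|=|vy|$ whenever $|y|\leq N$. If $h\leq M\delta$, take $y=v^{-1}$ to get $u=1$, a contradiction.

Otherwise, let $vg$ be an $(h-M\delta)$-ancestor of $v$, so $|g|=M\delta$. For $0\leq k\leq M$, induction gives $|vu^k|=h$ and $|vu^kg|=h-M\delta$. Hence $vu^kg$ is an $(h-M\delta)$-ancestor of $vu^k$. As $(v\cdot vu^k)\geq h-M\delta$, property (H) gives $|g^{-1}u^kg|\leq\delta$. Two of these $M+1$ elements coincide, so $u$ has finite order. This is again a contradiction.
\end{proof}

\subsection{Dimension}

Bestvina and Mess \cite{BM} proved that a non-trivial torsion-free hyperbolic group has cohomological dimension $\dim\partial G+1$. We also use three classical theorems on separable metrizable spaces \cite[Chapters II and III]{HW}.
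\begin{enumerate}
\item A countable union of closed subspaces of dimension at most $n$ has dimension at most $n$.
\item A space of dimension at most one is a union of two subspaces of dimension at most zero.
\item Two disjoint closed sets can be separated by a closed set which misses any given subspace of dimension at most zero.
\end{enumerate}
By the first of these, $\dim\overline G\leq1$ for infinite $G\in\mathcal H$. We write $\Fr W$ for the topological frontier of a set $W$.

\begin{lemma}\label{frontier}
Let $Z$ be compact and metrizable with $\dim Z\leq1$. Let $O\subset U\subset Z$ with $O$ closed and $U$ open, and let $F\subset Z$ be closed with $\dim F\leq0$. There is an open set $W$ with $O\subset W\subset\overline W\subset U$, such that $\Fr W$ misses $F$ and has dimension at most zero.
\end{lemma}

\begin{proof}
Write $Z=Z_0\cup Z_1$ with $\dim Z_i\leq0$. In the space $Z_0\cup F$, the set $F$ is closed and its complement is a countable union of closed subsets of dimension at most zero. Hence $\dim(Z_0\cup F)\leq0$. Separate $O$ from $Z\setminus U$ by a closed set $L$ missing $Z_0\cup F$, and let $W$ be the side containing $O$. Then $\Fr W\subset L\subset Z_1\setminus F$.
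\end{proof}

\section{Hyperbolic groups which occur in $2V$}

In this section we show that each $G\in\mathcal H$ has a demonstrative embedding in $2V$. We may assume that $G$ is infinite.

\subsection{Cutting the group into layers}

For an integer $R>0$, put $S_j=\Sigma_{jR}$ and $S=\bigcup_{j\geq0}S_j$. Two distinct elements of the same $S_j$ are \emph{neighbours} if their distance is at most $3\delta$. The next proposition holds all the geometry we need. The hypothesis on dimension is used only for its second point.

\begin{proposition}\label{layers}
There are an integer $R>0$, a map $\alpha:G\to S$ with finite fibres, and a function $T$ on $G$ with finitely many values, which have the following properties.
\begin{enumerate}
\item We have $\alpha(1)=1$ and $\alpha(S_{j+1})\subset S_j$. The images of two neighbours are equal or are neighbours.
\item On a subset of $S_{j+1}$ of diameter at most $9\delta$, the map $\alpha$ takes at most two values.
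\item Let $g\in G$ and $a\in A$. In the pair $\alpha(g),\alpha(ga)$, possibly after applying $\alpha$ once more to one member, the two members are equal or are neighbours.
\item The value $T(1)$ is taken only at $1$. Suppose $v,v'\in S$ have $T(v)=T(v')$, and put $\gamma=v'v^{-1}$. Then $\gamma\,\alpha^{-1}(v)=\alpha^{-1}(v')$. If $x\in S\setminus\{1\}$ and $\alpha(x)=v$, then $\gamma x\in S$, and $\gamma$ carries the neighbours of $x$ onto those of $\gamma x$. Moreover,
\[
T(\gamma y)=T(y)\quad\text{and}\quad\alpha(\gamma y)=\gamma\,\alpha(y)
\]
whenever $y$ is $x$ or a neighbour of $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $N\geq\max(N_0+2\delta,\,3M\delta)$, and put $t=t_N$ and $T=t_{N+3\delta}$.

\medskip\noindent\emph{Covering the complement of a ball.}
The sets $O_v$, for $v\in\Sigma_h$, cover the clopen set $Z_h=\overline G\setminus\{g:|g|<h\}$. By (H), two of them can meet only if their indices are within $\delta$. For $v\in\Sigma_h$ put
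\[
U_v=Z_h\setminus\bigcup\{O_w: w\in\Sigma_h,\ d(v,w)>\delta\}.
\]
This is an open set containing $O_v$. Every $h$-ancestor of an element of $G\cap U_v$ lies within $\delta$ of $v$. If $w\in\Sigma_h$ and $U_v$ meets $U_w$, then $d(v,w)\leq2\delta$.

We can also obtain $U_v$ by taking the union of the $O_w$ with $d(v,w)\leq\delta$, and removing the $O_w$ with $\delta<d(v,w)\leq2\delta$, where $w$ ranges over $\Sigma_h$. Hence the pair $(v^{-1}O_v,v^{-1}U_v)$ depends only on $t(v)$.

List the values of $t$ as $t^1,\ldots,t^m$, with corresponding pairs $(O^i,U^i)$. Apply Lemma \ref{frontier} successively to choose open sets $W^i$ with $O^i\subset W^i\subset\overline{W^i}\subset U^i$. We ask that $\Fr W^i$ have dimension at most zero, and that it miss $u\Fr W^l$ for all $l<i$ and $|u|\leq2\delta$. Put $W_v=vW^i$ when $t(v)=t^i$. Lemma \ref{separation} now gives
\begin{equation}\label{disjoint}
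\Fr W_v\cap\Fr W_w=\emptyset\qquad\text{for distinct }v,w\in\Sigma_h .
\end{equation}

For $|x|\geq h$, consider the elements $v\in\Sigma_h$ with $x\in W_v$. There is at least one. Any two are within $2\delta$, so they have different values of $t$. Let $\pi_h(x)$ be the one whose value comes first in our list. It lies within $\delta$ of every $h$-ancestor of $x$, so (H) gives
\begin{equation}\label{close}
d\bigl(\pi_h(x),\pi_h(y)\bigr)\leq3\delta\qquad\text{whenever }(x\cdot y)\geq h.
\end{equation}

\medskip\noindent\emph{Choosing $R$.}
Say that a set $W$ \emph{splits} $E$ if $E$ meets both $W$ and its complement. We claim that the following holds for all large $R$ and all $h$: a subset $E\subset\Sigma_{h+R}$ of diameter at most $9\delta$ is split by $W_v$ for at most one $v\in\Sigma_h$.

Suppose $R\geq9\delta$, and $E$ is split by $W_v$ and $W_w$ with $v\neq w$. By (H), $d(v,w)\leq3\delta$. So the pair $(v^{-1}W_v,v^{-1}W_w)$ belongs to a finite list of pairs, independent of $h$ and $R$. By \eqref{disjoint}, the two sets in each such pair have disjoint frontiers. Both sets split $v^{-1}E$, whose elements have length at least $R$. If this happened for arbitrarily large $R$, one pair would split a sequence of sets of bounded diameter going to infinity. A subsequence would converge to a point of $\partial G$ lying in both frontiers. This proves the claim.

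Fix $R\geq N+6\delta$ for which the claim holds. Define
\[
\alpha(g)=\pi_{jR}(g),\qquad\text{where } j=\max\bigl(0,\lfloor |g|/R\rfloor-1\bigr).
\]
Since $d(g,\alpha(g))\leq2R+\delta$, the fibres of $\alpha$ are finite.

\medskip\noindent\emph{Checking the four points.}
The first point follows from \eqref{close}. In the second, membership in $W_v$ is constant on the given set for all but at most one $v\in S_j$, so $\pi_{jR}$ takes at most two values there.

The third point follows from \eqref{close} if $\alpha(g)$ and $\alpha(ga)$ lie in the same layer. Otherwise, by symmetry, we may suppose $\alpha(g)\in S_j$ and $v=\alpha(ga)\in S_{j+1}$. As $v$ is within $\delta$ of a $(j+1)R$-ancestor of $ga$, we have $(v\cdot g)\geq(j+1)R-\delta-1\geq jR$. Now apply \eqref{close} to $v$ and $g$.

For the fourth point, $T$ singles out $1$ because every other element is adjacent to a shorter one. So assume $v\in S_j$ and $v'\in S_{j'}$ with $j,j'\geq1$. The translation $\gamma$ matches the elements $w\in S_j$ within $3\delta$ of $v$ with the elements of $S_{j'}$ within $3\delta$ of $v'$. For these $w$ we have $t(\gamma w)=t(w)$ and $\gamma W_w=W_{\gamma w}$. If $y$ has a $jR$-ancestor within $2\delta$ of $v$, then
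\begin{equation}\label{height}
|y|-jR=\min\{d(w,y): w\in S_j,\ d(v,w)\leq2\delta\},
\end{equation}
and the corresponding formula holds at $v'$.

Let $g\in G\cap W_v$, so that $\gamma g\in W_{v'}$. By \eqref{height}, $|\gamma g|-j'R=|g|-jR$. Every $w\in S_j$ with $g\in W_w$ is within $2\delta$ of $v$, and likewise for $\gamma g$ and $v'$. Hence $\pi_{jR}(g)=v$ exactly when $\pi_{j'R}(\gamma g)=v'$. It follows that $\gamma\,\alpha^{-1}(v)=\alpha^{-1}(v')$, and that $\gamma x\in S_{j'+1}$ for $x$ as in the statement.

If $d(x,y)\leq R$, then $(x\cdot y)\geq jR$, so the $jR$-ancestors of $y$ are within $2\delta$ of $v$. The same reasoning applies to $\gamma x$, $\gamma y$ and $v'$. By \eqref{height},
\[
|\gamma y|-|\gamma x|=|y|-|x|\qquad\text{whenever }d(x,y)\leq R.
\]
Since $R\geq N+6\delta$, this proves the assertions about neighbours and about $T$. Finally, let $y$ be a neighbour of $x$. Every $w\in S_j$ with $y\in W_w$ is within $3\delta$ of $v$, and likewise for $\gamma y$ and $v'$. Hence $\alpha(\gamma y)=\gamma\,\alpha(y)$.
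\end{proof}

\subsection{A tree with finitely many types}

We call the elements of $S$ \emph{vertices}. An \emph{edge} is an ordered pair $\nu=(x,y)$ of neighbours, and its \emph{reverse} is $\bar\nu=(y,x)$. The \emph{nodes} are the vertices, the edges, and one extra symbol $*$. The \emph{origin} $o(\nu)$ of the vertex $x$ or the edge $(x,y)$ is $x$, and $o(*)=1$.

Put $e(1)=*$. For any other vertex $x$, put
\[
e(x)=\begin{cases}
(\alpha(x),\alpha(y))&\text{if $x$ has a neighbour $y$ with $\alpha(y)\neq\alpha(x)$,}\\
\alpha(x)&\text{otherwise.}
\end{cases}
\]
This is a well-defined node by the first two points of Proposition \ref{layers}. The \emph{parent} of a node $\nu\neq*$ is $e(o(\nu))$. This makes the nodes into a locally finite tree with root $*$.

An edge $(x,y)$ is \emph{new} if $\alpha(x)=\alpha(y)$, and \emph{old} otherwise. The parent of an old edge $(x,y)$ is the edge $(\alpha(x),\alpha(y))$. For new edges we have the following.

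\begin{lemma}\label{newEdges}
Let $(x,y)$ be a new edge and put $v=\alpha(x)$. Either $e(x)=e(y)$, or one of these nodes is $v$ and the other is an edge with origin $v$. In particular, $(x,y)$ and $(y,x)$ have the same grandparent.
\end{lemma}

\begin{proof}
Both nodes have origin $v$, so both have parent $e(v)$. Suppose they are different edges. Then there are neighbours $x'$ of $x$ and $y'$ of $y$ such that $\alpha$ takes three values on $\{x',x,y,y'\}$. This set has diameter at most $9\delta$, contrary to Proposition \ref{layers}.
\end{proof}

We colour the edges by induction on the layer. A new edge $(x,y)$ is \emph{red} if at least one of $e(x)$ and $e(y)$ is an old blue edge, and is \emph{blue} otherwise. An old edge takes the colour of its parent. An edge and its reverse have the same colour.

Next we give each node a \emph{type}, and each edge a \emph{label}. Nodes of the four kinds below always have different types.
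\begin{enumerate}
\item The root has type $*$.
\item The type of a vertex $v$ consists of $T(v)$ and the set of $v^{-1}w$ for which $(v,w)$ is an old blue edge.
\item The type of a new edge $(v,w)$ consists of $T(v)$, $T(w)$, $v^{-1}w$ and its colour. Its label is its type.
\item The label of an old edge $(v,w)$ is the label of its parent. Its type consists of $T(v)$, $T(w)$, $v^{-1}w$ and its label.
\end{enumerate}
We consider only types which occur. The type of a new edge mentions no earlier label, so there are finitely many labels and finitely many types. The type $\tau$ of an edge determines the type $\bar\tau$ of its reverse. Also $\bar\tau\neq\tau$, since $G$ has no element of order two.

\begin{lemma}\label{children}
If $\mu$ and $\mu'$ have the same type, then left translation by $\gamma=o(\mu')o(\mu)^{-1}$ is a type-preserving bijection from the children of $\mu$ to the children of $\mu'$.
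\end{lemma}

\begin{proof}
We may assume $\mu\neq*$. Put $v=o(\mu)$, and note that $\gamma\mu=\mu'$. By the fourth point of Proposition \ref{layers}, $\gamma e(x)=e(\gamma x)$ for each vertex $x\neq1$ with $\alpha(x)=v$. Thus $\gamma$ matches the children of $\mu$ with those of $\mu'$. It also preserves the values of $T$ and the distinction between new and old edges.

It remains to consider colours and labels. Let $e(x)=\mu$. There are old edges with origin $x$ only if $\mu$ is an edge, and these inherit the label and colour of $\mu$. This deals with old edges and with the vertex $x$. Now let $(x,y)$ be new. If $\mu$ is an edge, then by Lemma \ref{newEdges} the edge $(x,y)$ is red exactly when $\mu$ is old and blue. If $\mu=v$, then $(x,y)$ is red exactly when $e(y)$ is an old blue edge, and this is recorded in the type of $v$.
\end{proof}

If $\nu$ has parent $\mu$, the \emph{arrow} of $\nu$ is the pair consisting of the type $\sigma$ of $\mu$ and the relative position $o(\mu)^{-1}\nu$. By Lemma \ref{children} it determines the type $\tau$ of $\nu$, and we regard it as an arrow from $\sigma$ to $\tau$. The types and arrows form a finite directed graph, in which only $*$ has no incoming arrow. A node of type $\sigma$ has exactly one child for each arrow leaving $\sigma$. So nodes correspond bijectively to directed paths starting at $*$. We call the path of a node its \emph{address}.

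Let $\eps$ be the arrow of an old edge $(x,y)$ with parent $(v,w)$. Since the type of the parent records $v^{-1}w$, the arrow $\eps$ determines the arrow $\bar\eps$ of $(y,x)$. For an old edge type $\tau$, the map $\eps\mapsto\bar\eps$ is a bijection from the arrows into $\tau$ to the arrows into $\bar\tau$.

\subsection{Writing addresses in two coordinates}

For each type $\tau\neq*$, choose a bijection $\eps\mapsto c(\eps)$ from the arrows into $\tau$ onto a code. For old edge types, make these choices so that $c(\bar\eps)=c(\eps)$. This is possible because $\bar\tau\neq\tau$.

Let $\lambda$ be a red label, that is, the type of a new red edge. By Lemma \ref{newEdges}, each arrow $\eps$ into $\lambda$ starts at a vertex type or at an old blue type. Let $P_\lambda$ consist of
\begin{enumerate}
\item the words $c(\eps)$, where $\eps$ goes from an old blue type to $\lambda$, and
\item the words $c(\eps)c(\eps')$, where $\eps$ goes from a vertex type $\sigma$ to $\lambda$ and $\eps'$ is an arrow into $\sigma$.
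\end{enumerate}
Then $P_\lambda$ is a code.

To each arrow $\eps$, with target $\tau$, we assign an insertion $\Theta_\eps:\C^2\to\C^2$ as follows.
\[
\begin{array}{lll}
\text{$\tau$ a vertex type or a new edge type:}&(X,Y)\mapsto(c(\eps)X,\,Y),&\\[2pt]
\text{$\tau$ old and blue:}&(X,Y)\mapsto(X,\,c(\eps)Y),&\\[2pt]
\text{$\tau$ old and red, with label $\lambda$:}&(pX,Y)\mapsto(p\,c(\eps)X,\,Y)&(p\in P_\lambda).
\end{array}
\]
By Lemma \ref{insertion}, the images of the maps $\Theta_\eps$ with a given target partition $\C^2$. For a node $\nu$ with address $\eps_1\cdots\eps_k$, put $\Theta_\nu=\Theta_{\eps_1}\cdots\Theta_{\eps_k}$. In particular, $\Theta_*$ is the identity.

\begin{lemma}\label{dense}
Fix a type $\tau$. As $\nu$ ranges over the nodes of type $\tau$, the images of the maps $\Theta_\nu$ are pairwise disjoint, and their union is dense in $\C^2$.
\end{lemma}

\begin{proof}
If two of the images meet, then the two addresses end in the same arrow. Cancel it and repeat. Since no arrow enters $*$, the two addresses are exhausted together, so they are equal.

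We now show that every box $B$ meets one of the images. We use induction on the size of $B$ and, for a fixed size, on the distance from $*$ to $\tau$ in the graph of types. The case $\tau=*$ is clear. Otherwise, let $\eps_0$ be the last arrow of a shortest path from $*$ to $\tau$. Lemma \ref{insertion} gives an arrow $\eps$ from some $\sigma$ to $\tau$, and a box $B'$ with $B'\Theta_\eps\subset B$. Either $B'$ is of smaller size, or $B'=B$ and $\eps=\eps_0$. In both cases, induction shows that $B'$ meets the image of $\Theta_\mu$ for some $\mu$ of type $\sigma$. The child of $\mu$ with arrow $\eps$ is the required node.
\end{proof}

\subsection{Crossing an edge}

The addresses of an old edge and its reverse may differ along an arbitrarily long final segment. Nevertheless, finitely many elements of $2V$ suffice to pass from one to the other.

\begin{lemma}\label{crossing}
For each label $\lambda$ there is $\Phi_\lambda\in2V$ such that $\Theta_\nu\Phi_\lambda=\Theta_{\bar\nu}$ for every edge $\nu$ with label $\lambda$.
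\end{lemma}

\begin{proof}
Let $\eps'\eps$ be a path of two arrows ending at $\lambda$. Starting from any node $\rho$ of its initial type, it leads to a new edge $(x,y)$. By Lemma \ref{newEdges}, the reverse $(y,x)$ is also a grandchild of $\rho$. It is reached by a path $\eta'\eta$ ending at $\bar\lambda$, which we call the \emph{mate} of $\eps'\eps$.

The mate does not depend on $\rho$. Indeed, put $v=\alpha(x)$. The arrows $\eps'$ and $\eps$ determine $o(\rho)^{-1}v$, $T(v)$, $v^{-1}x$ and $v^{-1}y$. By Proposition \ref{layers}, they therefore determine $v^{-1}e(y)$, and hence $\eta'$ and $\eta$. Taking the mate twice returns the original path. So we have a bijection between the two-arrow paths ending at $\lambda$ and those ending at $\bar\lambda$.

The images of the maps $\Theta_{\eps'}\Theta_\eps$ partition $\C^2$, and so do the images of the maps $\Theta_{\eta'}\Theta_\eta$. Hence there is a unique $\Phi_\lambda\in2V$ with
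\[
\Theta_{\eps'}\Theta_\eps\Phi_\lambda=\Theta_{\eta'}\Theta_\eta
\]
for all these paths. This proves the lemma for new edges.

For old edges we use induction on the layer. It is enough to show that
\begin{equation}\label{commute}
\Theta_\eps\Phi_\lambda=\Phi_\lambda\Theta_{\bar\eps}
\end{equation}
whenever $\eps$ is the arrow of an old edge $\nu$ with label $\lambda$. For if $\mu$ is the parent of $\nu$, then
\[
\Theta_\nu\Phi_\lambda=\Theta_\mu\Theta_\eps\Phi_\lambda=\Theta_\mu\Phi_\lambda\Theta_{\bar\eps}=\Theta_{\bar\mu}\Theta_{\bar\eps}=\Theta_{\bar\nu}.
\]
There are two cases. In both, put $c=c(\eps)=c(\bar\eps)$.

\medskip\noindent\emph{Suppose $\lambda$ is blue.}
The parent of a new blue edge is never an old blue edge. So each of the maps used to define $\Phi_\lambda$ acts on the first coordinate alone, and $\Phi_\lambda=\varphi\times\mathrm{id}$ for some homeomorphism $\varphi$ of $\C$. Both $\Theta_\eps$ and $\Theta_{\bar\eps}$ are the map $(X,Y)\mapsto(X,cY)$, which commutes with $\Phi_\lambda$.

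\medskip\noindent\emph{Suppose $\lambda$ is red.}
The map of each two-arrow path ending at $\lambda$ has the form $(X,Y)\mapsto(pX,qY)$ with $p\in P_\lambda$, by the definition of $P_\lambda$. The map of its mate has the form $(X,Y)\mapsto(p'X,q'Y)$ with $p'\in P_{\bar\lambda}$. The boxes $[p]\times[q]$ partition $\C^2$, and $\Phi_\lambda$ sends $(pX,qY)$ to $(p'X,q'Y)$. Both sides of \eqref{commute} therefore send $(pX,qY)$ to $(p'cX,q'Y)$.
\end{proof}

\subsection{Assembling the demonstrative action}

For a vertex type $\tau$, put $K_\tau=v^{-1}\alpha^{-1}(v)$, where $v$ is any vertex of type $\tau$. This finite set is independent of $v$ by Proposition \ref{layers}. Take a copy $\C^2_\tau$ of $\C^2$ for every type $\tau$. Take a further copy $\C^2_{\tau,k}$ for every vertex type $\tau$ and every $k\in K_\tau$, and put
\[
\Omega=\bigsqcup_{\tau,k}\C^2_{\tau,k}.
\]
We regard $\Theta_\nu$ as taking values in $\C^2_\tau$, where $\tau$ is the type of $\nu$.

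Let $g\in G$, let $v=\alpha(g)$ have type $\tau$, and put $k=v^{-1}g$. Define $\iota_g:\C^2\to\Omega$ to be the map $\Theta_v$, with values taken in $\C^2_{\tau,k}$, and let $B_g$ be its image. By Lemma \ref{dense}, the non-empty clopen sets $B_g$ are pairwise disjoint and their union is dense in $\Omega$.

\begin{lemma}\label{generators}
For each $a\in A$ there is a tame map $f_a:\Omega\to\Omega$ with $\iota_gf_a=\iota_{ga}$ for all $g\in G$.
\end{lemma}

\begin{proof}
We define a finite set of injective tame maps, called \emph{moves}, each with a \emph{weight} in $G$.
\begin{enumerate}
\item An arrow $\eps$ from $\sigma$ to $\tau$ gives the move $\Theta_\eps:\C^2_\sigma\to\C^2_\tau$. Its weight is $o(\mu)^{-1}o(\nu)$, where $\nu$ is any node with arrow $\eps$ and $\mu$ is its parent.
\item An edge type $\tau$ with label $\lambda$ gives the move $\Phi_\lambda:\C^2_\tau\to\C^2_{\bar\tau}$. Its weight is $v^{-1}w$, where $(v,w)$ is any edge of type $\tau$.
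\item A vertex type $\tau$ and an element $k\in K_\tau$ give the identity map $\C^2_\tau\to\C^2_{\tau,k}$, with weight $k$.
\item The inverse of each of these maps is a move, with the inverse weight.
\end{enumerate}

Call the maps $\Theta_\nu$ and $\iota_g$ \emph{charts}, and say that they are \emph{based} at $o(\nu)$ and $g$, respectively. Let $z\in\C^2$ and let $\kappa$ be a chart based at $b$. If a move of weight $u$ is defined at $z\kappa$, then it sends this point to $z\kappa'$ for a chart $\kappa'$ based at $bu$. For $\Theta_\eps$, this holds because each node of type $\sigma$ has a child with arrow $\eps$. For $\Theta_\eps^{-1}$, it holds because $z\Theta_\nu$ lies in the image of $\Theta_\eps$ only if $\eps$ is the arrow of $\nu$. For the second kind of move and its inverse it is Lemma \ref{crossing}, and for the third kind it is the definition of $\iota_g$.

Let $\Psi_a$ be the finite set of compositions of at most ten moves which start and end in $\Omega$, and whose weights multiply, in order, to $a$. By the previous paragraph,
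\begin{equation}\label{agree}
z\iota_g\psi=z\iota_{ga}\qquad\text{whenever $\psi\in\Psi_a$ is defined at $z\iota_g$.}
\end{equation}

We claim that for each $g$, some $\psi\in\Psi_a$ is defined on all of $B_g$. If $v$ and $w$ are neighbours, then five moves take $\Theta_v$ to $\Theta_w$, by way of the nodes
\[
v,\quad e(v),\quad (v,w),\quad (w,v),\quad e(w),\quad w.
\]
If $v\neq1$, then $e(v)$ is either $\alpha(v)$ or a sibling of $\alpha(v)$. So at most three moves take $\Theta_v$ to $\Theta_{\alpha(v)}$, or back. By the third point of Proposition \ref{layers}, at most eight moves take $\Theta_{\alpha(g)}$ to $\Theta_{\alpha(ga)}$. With one more move at each end, we take $\iota_g$ to $\iota_{ga}$. The weights multiply to $g^{-1}ga=a$, which proves the claim.

The domains of the maps in $\Psi_a$ are finitely many clopen sets covering a dense subset of $\Omega$, so they cover $\Omega$. By \eqref{agree}, any two of these maps agree on a dense subset of the intersection of their domains, and hence on all of it. Together they define $f_a$.
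\end{proof}

We can now prove our first theorem.

\begin{proof}[Proof of Theorem \ref{embedding}, and of sufficiency in Theorem \ref{demonstrative}]
Suppose $a_1\cdots a_k=1$ in $G$, with each $a_i\in A$. By Lemma \ref{generators}, the map $f_{a_1}\cdots f_{a_k}$ fixes every $B_g$ pointwise. These sets have dense union, so it is the identity of $\Omega$. In particular, each $f_a$ is a tame bijection with inverse $f_{a^{-1}}$. Hence $a\mapsto f_a$ extends to a homomorphism $g\mapsto f_g$ from $G$ to the group of tame bijections of $\Omega$, which is $2V$.

We have $B_1f_g=B_g$, and this set is disjoint from $B_1$ when $g\neq1$. Thus the homomorphism is injective and its image is demonstrative.
\end{proof}

\section{Non-embedding results}

It remains to show that a torsion-free hyperbolic group outside $\mathcal H$ has no demonstrative embedding in $2V$. The following lemma is an instance of the obstruction in \cite{MatteBon}. We include the short proof.

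\begin{lemma}\label{asdim}
A finitely generated demonstrative subgroup $G\leq2V$ has asymptotic dimension at most two.
\end{lemma}

\begin{proof}
Let $U$ be a non-empty open set moved off itself by every non-trivial element of $G$. Choose $z=(X,Y)\in U$ with neither coordinate eventually periodic. Let $\mathcal T_X$ be the graph on the sequences which share a tail with $X$, in which each sequence $X'$ is joined to $0X'$ and $1X'$. This is a trivalent tree. Define $\mathcal T_Y$ in the same way.

The map $g\mapsto zg$ from $G$ to $\mathcal T_X\times\mathcal T_Y$ is injective, since $z\in U$. It is Lipschitz, since each generator is given by finitely many prefix replacements. An injective Lipschitz map between graphs of bounded degree cannot lower asymptotic dimension from its source to its target \cite{BST}. A product of two trees has asymptotic dimension at most two, so the same bound holds for $G$.
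\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{demonstrative}]
Let $G$ be a non-trivial torsion-free hyperbolic group with a demonstrative embedding in $2V$. Buyalo and Lebedeva \cite{BL} proved that the asymptotic dimension of $G$ is $\dim\partial G+1$. By \cite{BM}, this is also its cohomological dimension. Lemma \ref{asdim} now gives $G\in\mathcal H$.
\end{proof}

\end{document}
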